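\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{Le}{Lemma}[subsection]
\newtheorem{Tq}[Le]{Theorem}
\newtheorem*{Qu}{Question}
\newtheorem*{T}{Theorem}
\newtheorem{C}{Corollary}
\newtheorem*{LemA}{Lemma A}
\newtheorem*{LemB}{Lemma B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
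\newcommand{\cH}{\mathcal{H}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Eell}{\mathcal{E}_{\mathrm{ell}}}

\title{Automorphic description of the cohomology\\ of Newton strata of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Consider a Shimura variety of abelian type whose group has simply connected derived group and cuspidal centre, at a prime of hyperspecial level. For every Newton stratum we give an explicit formula, in terms of automorphic representations, for the alternating trace of Frobenius and Hecke operators on compactly supported cohomology. The variety may be non-compact and may have endoscopy. The formula is unconditional: it uses neither Arthur's conjectures nor the weighted fundamental lemma. The argument also applies to the whole Shimura variety. It shows that a power of the Hasse--Weil zeta function is, up to finitely many Euler factors, a product of integral powers of automorphic $L$-functions. The proof replaces the analysis of boundary terms by an interpolation in the spherical Hecke algebra at an auxiliary prime.
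\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{General context and motivation}
Langlands \cite{La77} proposed to compute the zeta function of a Shimura variety in three steps: count points modulo $p$, stabilize the count, and read the result as a trace on automorphic forms. For abelian type, the first two steps were completed by Kisin--Shin--Zhu \cite{KSZ}, following Kottwitz \cite{Ko90}. Kelkar \cite{Ke} refined them to a single Newton stratum, with the following question in view.

\begin{Qu}
Which automorphic representations make up the compactly supported Euler characteristic of a Newton stratum, and with which Frobenius eigenvalues?
\end{Qu}

Kret \cite{Kr1,Kr2} and Liu \cite{Li} answered it for certain strata of Kottwitz varieties, which are compact and have no endoscopy. In general the third step has remained open, even for the whole variety. Stabilization produces the \emph{elliptic} parts of stable trace formulas of quasi-split groups, and an elliptic part is not a trace. The usual plan is to account for the missing non-elliptic terms, using the Baily--Borel boundary in the non-compact case, and then to invoke the endoscopic classification. These are the two obstacles singled out in the introduction of \cite{KSZ}.

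Results exist for particular families. See Laumon \cite{Lau} and Weissauer \cite{We} for Siegel threefolds, Morel \cite{Mo10,Mo11} for unitary and Siegel varieties, and Zhu \cite{Zh} for orthogonal varieties. The related problem for Igusa varieties has been treated for unitary groups \cite{Sh,CS}; see \cite{BMS} for its status.

This paper answers the Question for every stratum of every Shimura variety covered by \cite{Ke}. These include the Siegel varieties, the PEL varieties of types A and C, and the $\mathrm{GSpin}$ varieties. The method is uniform in the group and goes around both obstacles.

\subsection{Statement of main result}
Throughout, $(G,X)$ is a Shimura datum of abelian type satisfying the hypotheses of \cite{Ko90,Ke}:
\begin{itemize}
\item[] (\textbf{Hyp 1}) $G^{\mathrm{der}}$ is simply connected;
\item[] (\textbf{Hyp 2}) the centre of $G$ has the same split rank over $\Q$ and over $\R$.
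\end{itemize}
Let $c_b(n,f^p,\xi)$ be the alternating trace of $\Frob_q^n\times f^p$ on the compactly supported cohomology of the Newton stratum indexed by $b\in B(G_{\Q_p},\mu_h^{-1})$, with coefficients in $\mathcal F_\xi$. We also allow the symbol $b=*$, which stands for the whole Shimura variety.

\begin{T}
With the notation of Section \ref{details}, for every $b$ (including $b=*$), every $f^p$ and every $n\in\Z$,
\begin{equation}\label{main}
c_b(n,f^p,\xi)=\sum_{\Pi=(\cH,\theta,Q,\pi)} m(\Pi)\;\Theta_\Pi(f^p)\;\Lambda_b(\Pi,n;\omega_Q).
\end{equation}
The sum is over the spectral data for which $\cH\in\Eell(G)_b$ is unramified outside $\Sigma$. It has finitely many non-zero terms.
\end{T}

Informally, $\pi$ is the finite part of an automorphic representation of a Levi subgroup of an inner form of an endoscopic group. The three factors have separate roles.
\begin{itemize}
\item $m(\Pi)$ is an automorphic multiplicity. It does not involve $b$, $n$ or $f^p$.
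\item $\Theta_\Pi(f^p)$ is the trace of the transfer of $f^p$ on the representation induced from $\pi^p$.
\item $\Lambda_b$ is an explicit sum of $n$-th powers, read off from the Jacquet modules of $\pi_p$. It carries the Frobenius eigenvalues.
\end{itemize}
The formula determines the virtual $G(\A_f^p)\times\Frob_q^{\Z}$-module of each stratum, and in particular its zeta function.

On the part of the cohomology that is neither endoscopic nor Eisenstein, only $G$ itself is needed. The following extends the shape of Kret's formula to all of our varieties and strata. The notation is explained in Section \ref{primitive}.

\begin{C}\label{cor1}
If $\fc$ is a primitive Hecke eigensystem, then the $\fc$-part of $c_b(n,f^p,\xi)$ equals
$$\frac1{\mathsf d(G)}\sum_{\pi\in\fc}m_G(\pi)\,\tr\pi^p(f^p)\,\Lambda_b(\pi_p,n).$$
\end{C}

The case $b=*$ solves Langlands' problem for these varieties, in the following form. Let $S_K$ be the Shimura variety at a neat level $K$, of dimension $d$ over the reflex field $E$. For a large finite set $\Sigma$ of primes put
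$$\zeta^\Sigma(S_K,\xi,z)=\prod_{\mathfrak p\nmid\Sigma}\ \prod_i\det\bigl(1-N\mathfrak p^{-z}\Frob_{\mathfrak p}\mid H^i_c(S_{K,\overline E},\mathcal F_\xi)\bigr)^{(-1)^{i+1}}.$$

\begin{C}\label{cor2}
There are a finite set $\Sigma$, integers $N\geq1$ and $e_1,\dots,e_k$, cuspidal automorphic representations $\pi_i$ of inner forms $L_i$ of Levi subgroups of elliptic endoscopic groups of $G$, and finite dimensional representations $r_i$ of ${}^LL_i$, such that
$$\zeta^\Sigma(S_K,\xi,z)^N=\prod_{i=1}^k L^\Sigma(z-d/2,\pi_i,r_i)^{e_i}.$$
\end{C}

All these results concern alternating sums. We do not separate cohomological degrees, group the terms into Arthur packets, or claim that $N=1$.

\textbf{Idea of the proof.} Summing over pure inner forms turns a stable elliptic distribution into the elliptic part of the topological trace formula. Inverting that formula gives traces on Levi subgroups, but with the test function cut off by a cone (Lemma A). For large $n$ the cut-off is mostly decided at $p$, by the weights of the minuscule representation of $\hat G$. However, a weight can lie on a wall of the cone, as happens already for $\mathrm{GSp}_4$. The cut-off then falls on $f^p$, and the term is not a trace.

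We therefore send the Hecke operator at an auxiliary split prime to infinity in a generic direction, which moves everything off the walls. Both sides become finite sums of exponentials in the parameter of this operator. For the left side this holds because it is a trace on a finite dimensional space. The identity then persists when the parameter is brought back to zero.

This interpolation is the main new step. The other ingredients have precedents. The sum over pure inner forms is a variant of the $K$-groups of Kottwitz and Arthur \cite{Ar02}. Inverting the topological trace formula with obtuse cones goes back to Harder and Weissauer; see \cite[Ch.~2]{We}. Lemma B follows Clozel \cite{Cl89,Cl90} and Kret \cite{Kr1,Kr3}. Kret--Shin \cite{KS} use regular functions at an auxiliary prime to estimate boundary terms.

\subsection{Further details on main result}\label{details}
\subsubsection{Setup}
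\begin{itemize}
\item We identify $\overline\Q_\ell$ with $\CC$, and $\xi$ is an irreducible algebraic representation of $G_\CC$.
\item The prime $p\neq\ell$ is such that $G_{\Q_p}$ is unramified, and $K_p$ is hyperspecial. We fix $\mathfrak p\mid p$ in $E$, with residue field $\mathbb F_q$, and define $j$ by $p^j=q^n$.
\item The trace $c_b(n,f^p,\xi)$, for $f^p\in C_c^\infty(G(\A_f^p))$, is taken on $\varinjlim_{K^p}H^i_c(\overline S_{K^p}(b)_{\overline{\mathbb F}_q},\mathcal F_\xi)$. For $b=*$ it is taken on $\varinjlim_{K^p}H^i_c(S_{K^pK_p,\overline E},\mathcal F_\xi)$.
\item $\Sigma\not\ni p$ is a finite set of primes outside which $G$ is unramified and $f^p$ is the unit of a hyperspecial Hecke algebra.
\item $A_{G'}$ is the maximal split central torus of a reductive group $G'$. We fix an elliptic maximal torus $T_\infty$ of $G_\R$. By (Hyp 2), $T_\infty/A_G$ is anisotropic over $\R$.
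\item $\hat T\subset\hat G$ is a maximal torus, $\X=X^*(\hat T)$, and $W$ is the Weyl group. We fix $y\in\X_\R$ lying on no rational hyperplane.
\item $\varphi_b$ is the characteristic function of the orbit $W\overline\nu_G(b)\subset\X_\R$ of the Newton point, and $\varphi_*=1$.
\item $V$ is the usual representation of $\hat G\rtimes W_E$ with extreme weight $-\mu_h$ \cite[\S2.1]{Ko84a}. All $L$-groups are formed with Weil groups.
\item $\Eell(G)$ is the set of classes of elliptic endoscopic triples, $\Eell(G)_b$ is the subset defined in \cite[\S1.3]{Ke}, and $\Eell(G)_*=\Eell(G)$.
\end{itemize}

\textbf{Parabolic subgroups.} Let $G'$ be connected reductive over $k=\Q$ or $\Q_p$, with a fixed minimal parabolic subgroup and Levi factor. For a standard parabolic subgroup $P=MN$ put
$$\fa_P=\mathrm{Hom}(X^*_k(M),\R)=X^*(A_{\hat M})_\R,\qquad A_{\hat M}=(Z(\hat M)^{\Gamma_k})^0,\qquad a_P=\dim\fa_P .$$
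For $P\subset R$, the space $\fa_R$ is a subspace of $\fa_P$, and $\lambda\mapsto\lambda_R$ denotes the projection onto it. Let $\tau_P^R$ and $\hat\tau_P^R$ be the characteristic functions of the open acute and obtuse cones. The superscript is omitted when $R=G'$. Langlands' combinatorial lemma \cite[\S8]{Ar05} states that
\begin{equation}\label{langlands}
\sum_{R\supset P}(-1)^{a_R-a_{G'}}\tau_P^R(\lambda)\hat\tau_R(\lambda_R)
=\sum_{R\supset P}(-1)^{a_P-a_R}\hat\tau_P^R(\lambda)\tau_R(\lambda_R)
=\begin{cases}1,&P=G',\\0,&P\neq G'.\end{cases}
\end{equation}

For $k=\Q_p$, define $\val_P:M(\Q_p)\to\fa_P$ by $\langle\chi,\val_P(m)\rangle=\val_p\chi(m)$. For $k=\Q$, the same rule defines $\val_{P,v}:M(\Q_v)\to\fa_P$ at each prime $v$, and we put
$$\log_P=-\sum_v(\log v)\val_{P,v}:M(\A_f)\longrightarrow\fa_P.$$
We write $g_P$ for the normalized constant term of a test function $g$, averaged over a maximal compact subgroup in good position (hyperspecial at $p$ and almost everywhere). Thus $\tr\pi(g_P)=\tr(\Ind_P\pi)(g)$ for normalized induction. A function $g\in C_c^\infty(G'(\A_f))$ is \emph{regular} if, for every standard $P=MN$, no root of $A_M$ in $N$ vanishes at a point of $\log_P(\operatorname{supp}g_P)$.

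\textbf{Cohomology.} For $G'$ over $\Q$, let $X_{G'}=G'(\R)/K_\infty A_{G'}(\R)^0$, where $K_\infty$ is a maximal compact subgroup. For an algebraic representation $F$ of $G'_\CC$ put
$$[H^*(G',F)]=\sum_i(-1)^i\varinjlim_K H^i\bigl(G'(\Q)\backslash X_{G'}\times G'(\A_f)/K,\ F\bigr).$$
This is a virtual admissible representation of $G'(\A_f)$ under right translation. By Franke \cite[Thm.~18]{Fr}, it is the Euler characteristic of the relative Lie algebra cohomology of the space of automorphic forms, with coefficients in $F$. Its constituents are therefore finite parts of automorphic representations. We extend the notation linearly in $F$, and we set
$$F_P=F|_M\otimes\sum_i(-1)^i\textstyle\bigwedge^i(\Lie N)^*.$$

\subsubsection{Spectral data}
Let $\cH=(H,s,\eta)\in\Eell(G)$. We only consider triples for which $T_\infty$ transfers to $H_\R$, since the others contribute nothing. We extend $\eta$ to ${}^LH\to{}^LG$ as in Lemma \ref{coeff}, fix a Borel pair of $H$ over $\Q$, and identify the dual of its torus with $\hat T$. Lemma \ref{coeff} provides a complex multiple $\xi_\cH$ of a virtual algebraic representation of $H_\CC$. Its character on $T_\infty(\R)$ is
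$$\tr\xi_\cH(\gamma)=\langle\mu_h,s\rangle\,\Delta_\infty(\gamma,\gamma)\,\tr\xi(\gamma),$$
where $\Delta_\infty$ is the transfer factor and $h\in X$ factors through $T_\infty$.

Consider the finite set
$$\mathcal P(H)=\ker\Bigl[H^1(\Q,H)\to\prod_{v<\infty}H^1(\Q_v,H)\Bigr].$$
Each $\theta\in\mathcal P(H)$ defines a pure inner form $H_\theta$, and a trivialization of $\theta$ over $\A_f$ identifies $H_\theta(\A_f)$ with $H(\A_f)$. We adjust the trivialization by an element of $H(\A_f)$ so that a minimal parabolic pair of $H_\theta$ goes to the standard pair of the same type in $H$. A standard parabolic subgroup $Q=LU$ of $H_\theta$ then shares its finite adelic points, its group ${}^LL\subset{}^LH$, its space $\fa_Q$, its roots and its cones with a standard parabolic subgroup of $H$. Restriction to $A_{\hat L}\subset\hat T$ gives a surjection $\X_\R\to\fa_Q$, written $x\mapsto x_Q$.

A \emph{spectral datum} is a tuple $\Pi=(\cH,\theta,Q,\pi)$, with $\pi$ an irreducible admissible representation of $L(\A_f)$. Writing $\tau(H)$ for the Tamagawa number, put
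$$m(\Pi)=(-1)^{a_Q-a_H}\,\frac{\iota(G,H)\,\tau(H)}{|H^1(\R,T_\infty)|}\cdot\Bigl(\text{multiplicity of }\pi\text{ in }\delta_Q^{-1/2}\otimes[H^*(L,(\xi_\cH)_Q)]\Bigr).$$
Choose a transfer $h^p$ of $f^p$ to $H$, and put $\Theta_\Pi(f^p)=\tr(\Ind_Q\pi^p)(h^p)$.

In the next lemma, $h_\infty$ is Kottwitz's archimedean function and $\ST_e^H$ is the stable elliptic distribution. Both are recalled in Section \ref{reviewstf}.

\begin{LemA}
If $g\in C_c^\infty(H(\A_f))$ is regular, then
$$\iota(G,H)\ST_e^H(g\,h_\infty)=\sum_{\theta,Q,\pi}m(\cH,\theta,Q,\pi)\,\tr\pi\bigl(\hat\tau_Q(\log_Q)\,g_Q\bigr).$$
\end{LemA}

\subsubsection{The factor at $p$}
Suppose that $H$ is unramified at $p$. Choose an unramified local $L$-embedding $\eta_p$ extending $\hat H\to\hat G$. It differs from $\eta$ by the parameter of a character $\psi_p$ of $H(\Q_p)$, normalized as in \eqref{satake} below. If $\eta$ is unramified at $p$, we take $\eta_p=\eta$ and $\psi_p=1$.

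Fix $\Pi$, and let $P=MN$ run over the standard parabolic subgroups of the unramified group $L_{\Q_p}$.
\begin{itemize}
\item $\Sat_P(\Pi)$ is the multiset of Satake parameters $t\in\hat M\sigma$ of the unramified constituents of the normalized Jacquet module $r_P(\pi_p\otimes\psi_p)$. It is empty unless $\pi_p\otimes\psi_p$ has an Iwahori-fixed vector. Our convention is that the character of a split torus with parameter $t$ sends $x(p)$ to $x(t)$.
\item For $\lambda\in\fa_P$, the subspace $V_\lambda\subset V$ is the $\lambda$-weight space of $A_{\hat M}$, and $\lambda_Q$ is the image of $\lambda$ in $\fa_Q$.
\item Regarding each $\fa_R$ as a subspace of $\X_\R$, put
$$\epsilon_b(P,\lambda)=\sum_{P\subset R\subset L_{\Q_p}}(-1)^{a_P-a_R}\,\hat\tau_P^R(\lambda)\,\tau_R(\lambda_R)\,\varphi_b(\lambda_R).$$
\end{itemize}
For any function $\omega$ on $\fa_Q$ we define
\begin{equation}\label{local}
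\Lambda_b(\Pi,n;\omega)=q^{nd/2}\sum_P\ \sum_{t\in\Sat_P(\Pi)}\ \sum_{\lambda\in\fa_P}\omega(\lambda_Q)\,\epsilon_b(P,\lambda)\,\tr\bigl(s\,\eta_p(t)^j\mid V_\lambda\bigr).
\end{equation}
The function used in the Theorem is
$$\omega_Q=\frac1{|W|}\sum_{w\in W}\omega_Q^w,\qquad\omega_Q^w(\lambda)=\lim_{\varepsilon\to0^+}\hat\tau_Q\bigl(-\lambda-\varepsilon(wy)_Q\bigr).$$
It equals $1$ inside the negative obtuse cone and $0$ outside its closure, and it takes rational values on the boundary. For $Q=H_\theta$ it is identically $1$. The Theorem implies that the total in \eqref{main} is independent of $y$.

By \eqref{langlands}, $\epsilon_*(P,\lambda)$ is $1$ for $P=L_{\Q_p}$ and $0$ otherwise. So only representations with $\pi_p\otimes\psi_p$ unramified contribute to the whole variety, whereas a stratum also sees Iwahori-spherical ones.

\begin{LemB}
Let $n\geq1$, and let $h_p\chi_{b,n}^\cH$ be the truncated test function recalled in Section \ref{reviewstf}. For every function $\omega$ on $\fa_Q$,
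$$\tr\pi_p\bigl(\omega(j^{-1}\val_{Q,p})\,(h_p\chi^\cH_{b,n})_Q\bigr)=\Lambda_b(\Pi,n;\omega).$$
\end{LemB}

\subsubsection{Primitive eigensystems}\label{primitive}
An \emph{eigensystem} is a family $\fc=(\fc_v)$ of Satake parameters for $G$, taken up to changes at finitely many primes. We call $\fc$ \emph{primitive} if it is not the image of the Satake parameters of an automorphic representation of a group $L$ with $\dim L<\dim G$, where $L$ is an inner form of a Levi subgroup of an elliptic endoscopic group.

In Corollary \ref{cor1}, $\pi$ runs over the representations of $G(\A_f)$ with eigensystem $\fc$, and $m_G(\pi)$ is the multiplicity of $\pi$ in $[H^*(G,\xi)]$. For a real group $I$ with an elliptic maximal torus $T$ we put
$$\mathsf d(I)=\bigl|\ker[H^1(\R,T)\to H^1(\R,I)]\bigr|.$$
Finally, $\Lambda_b(\pi_p,n)$ is \eqref{local} for $L_{\Q_p}=G_{\Q_p}$, $s=1$ and $\omega=1$. In this case, if $P_b$ is the standard parabolic subgroup contracted by $b\neq*$, then
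$$\epsilon_b(P,\lambda)=\begin{cases}(-1)^{a_P-a_{P_b}}\,\hat\tau_P^{P_b}(\lambda),&\text{if }P\subset P_b\text{ and }\lambda_{P_b}=\overline\nu_G(b),\\0,&\text{otherwise.}\end{cases}$$

\subsection{Example: $\mathrm{GL}_2$ and $\mathrm{GSp}_4$}
These two computations illustrate the formula and are not used later. We take $\xi$ trivial and $f^p$ the unit of level one, so that $c_b$ counts points on the coarse moduli space.

For $\mathrm{GL}_2$, the table lists $m(\Pi)\Lambda_b$.
\begin{center}
\begin{tabular}{l|cc}
&ordinary&supersingular\\\hline
$Q=G$, $\pi$ trivial&$p^n$&$1$\\
$Q=G$, $\pi$ a newform $f$ of weight $2$ and level $p$&$-a_p(f)^n$&$a_p(f)^n$\\
$Q=B$, $\pi=\delta_B^{-1/2}$&$-1$&$0$
\end{tabular}
\end{center}
We recover the classical count $1+\sum_fa_p(f)^n$ of supersingular $j$-invariants in $\mathbb F_{p^n}$.

For $\mathrm{GSp}_4$, the weights of $V$ are $(\pm\frac12,\pm\frac12)$ modulo the centre. Two of them lie on the wall for the Siegel parabolic subgroup, where $\omega_Q=\frac12$. For $b=*$ and $n=1$ the contributions are as follows.
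\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l}
$H=G$, $Q=G$&$\frac12(p^3+p^2+p+1)$\\
$H=G$, $Q$ Siegel&$\frac14(p^3+p^2-p-1)$\\
$H=G$, $Q$ Klingen&$\frac12(p^3+p^2-p-1)$\\
$H=G$, $Q$ Borel&$\frac14(-p^3-2p^2+p+2)$\\
$H=(\mathrm{GL}_2\times\mathrm{GL}_2)/\mathbb G_m$, all $Q$&$\frac14(p^2-1)$
\end{tabular}
\end{center}
Their sum is $p^3+p^2$, the known number of $\mathbb F_p$-points of the coarse moduli space of principally polarized abelian surfaces.

\subsection*{Structure of the text}
Section \ref{prelim} states the three trace formulas that we quote. Section \ref{lemmas} proves Lemma A and Lemma B. Section \ref{mainproof} carries out the interpolation and deduces the Theorem and its corollaries.

\section{Preliminaries}\label{prelim}
\subsection{Review of the stable trace formula for Newton strata}\label{reviewstf}
We normalize measures and transfer factors as in \cite[\S4.3]{Ke}. The stable elliptic distribution is
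$$\ST_e^H(h)=\tau(H)\sum_\gamma|(H_\gamma/H^0_\gamma)(\Q)|^{-1}\SO_\gamma(h),$$
where $\gamma$ runs over the elliptic stable classes in $H(\Q)$.

The Newton point of $\gamma\in H(\Q_p)$ records the valuations of the eigenvalues of its semisimple part. Let $\chi^\cH_{b,n}(\gamma)$ be the value of $\varphi_b$ at $j^{-1}$ times this point. This is a locally constant class function \cite[Lemma B]{Ke}.

\begin{Tq}[\cite{Ke} for $b\neq*$; \cite{Ko90,KSZ} for $b=*$]\label{stf}
For fixed $f^p$ and all sufficiently large $n$,
$$c_b(n,f^p,\xi)=\sum_{\cH\in\Eell(G)_b}\iota(G,H)\ST_e^H(h^p\cdot h_p\chi^\cH_{b,n}\cdot h_\infty).$$
\end{Tq}

We need the following facts about the three factors; see \cite[\S7]{Ko90} and \cite[\S4.3]{Ke}.

\textbf{Away from $p$.} The function $h^p$ is any transfer of $f^p$. The term of $\cH$ vanishes if $H$ is ramified at $p$. It also vanishes if $H$ is ramified at a prime where $f^p$ is spherical for a hyperspecial subgroup \cite[Prop.~7.5]{Ko86}. Only finitely many triples are unramified outside $\Sigma$.

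\textbf{At $p$.} We have $h_p=\psi_p\,h_p^{\mathrm{ur}}$, where $h_p^{\mathrm{ur}}$ is the spherical function with Satake transform
\begin{equation}\label{satake}
t\longmapsto q^{nd/2}\tr\bigl(s\,\eta_p(t)^j\mid V\bigr),\qquad t\in\hat H\sigma .
\end{equation}
To see this from \cite[pp.~179--181]{Ko90}, write $s=s_0s_1$ with $s_0\in Z(\hat H)^{\sigma}$ and $s_1\in Z(\hat G)$. The allowed embedding used there sends $t$ to an element with norm $s_0\eta_p(t)^j$. The Satake transform of Kottwitz's function $\phi_j$ is $q^{nd/2}$ times the character of $V$ \cite[Thm.~2.1.3]{Ko84a}. The remaining scalar $\mu_h(s_1)^{-1}$ in the definition of $h_p$ is the action of $s_1$ on $V$.

\textbf{At $\infty$.} We call a semisimple element \emph{$\R$-elliptic} if it lies in an elliptic maximal torus over $\R$. For its connected centralizer $I$, let $\overline I$ be the real inner form that is anisotropic modulo the centre, and put $\overline v(I)=\vol(A_G(\R)^0\backslash\overline I(\R))$. The Kottwitz sign \cite{Ko83} is denoted by $e(\cdot)$.

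\begin{Le}\label{coeff}
The $L$-embedding $\eta$ can be chosen so that there is a complex multiple $\xi_\cH$ of a virtual algebraic representation of $H_\CC$ with the following properties.
\begin{enumerate}
\item $\tr\xi_\cH$ vanishes at semisimple elements that are not $(G,H)$-regular.
\item For semisimple $\gamma\in H(\R)$ with $I=H^0_\gamma$, we have $\SO_\gamma(h_\infty)=e(\overline I)\,\overline v(I)^{-1}\tr\xi_\cH(\gamma)$ if $\gamma$ is $\R$-elliptic, and $\SO_\gamma(h_\infty)=0$ otherwise.
\end{enumerate}
\end{Le}
\begin{proof}
By \cite[(7.4)]{Ko90} and \cite[Prop.~3.3.4, Rem.~3.3.5]{Mo10}, property (2) holds with $\tr\xi_\cH$ replaced by $\langle\mu_h,s\rangle\Delta_\infty(\gamma,\gamma)\tr\xi(\gamma)$. By the formula for $\Delta_\infty$ in \cite[\S7]{Ko90}, this function on $T_\infty(\R)$ is a constant multiple of
$$\chi(\gamma)\prod_{\alpha}\bigl(1-\alpha(\gamma)^{-1}\bigr)\tr\xi(\gamma).$$
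Here $\chi$ is a quasi-character, and $\alpha$ runs over those roots in a positive system for $G$ that are not roots of $H$.

We have $T_\infty(\R)=T^1\times A_G(\R)^0$ with $T^1$ compact. Every character of $T^1$ extends to an algebraic character of $T_{\infty,\CC}$. Twisting $\eta$ by $w\mapsto|w|^{\kappa}$, with $\kappa\in\Lie A_{\hat H}$, multiplies $\chi$ by an arbitrary quasi-character of $A_G(\R)^0$. So we may assume that $\chi$ is algebraic.

The displayed function is then a regular function on $T_{\infty,\CC}$. It is invariant under the Weyl group of $H$, because this group acts on $T_\infty(\R)$ by stable conjugacy and $T_\infty(\R)$ is Zariski dense. Hence it is the character of a virtual algebraic representation of $H_\CC$. Property (1) is visible from the product.
\end{proof}

\subsection{Review of the topological trace formula}
Let $I$ be connected reductive over $\Q$, and factor its Tamagawa measure into a finite and an archimedean part. If $I/A_I$ has an $\R$-anisotropic maximal torus, let $q(I)=\frac12\dim X_I$ and put
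\begin{equation}\label{euler}
\chi(I)=(-1)^{q(I)}\,\tau(I)\,\mathsf d(I)\,\vol\bigl(A_I(\R)^0\backslash\overline I(\R)\bigr)^{-1}.
\end{equation}
Otherwise put $\chi(I)=0$. By Harder's Gauss--Bonnet theorem, $\chi(I)/\vol(K)$ is the Euler characteristic of the locally symmetric space of $I$ at a neat level $K$; see \cite[\S6]{Ar89} and \cite[\S7]{GKM}.

For $G'$ connected reductive over $\Q$ and $g\in C_c^\infty(G'(\A_f))$, define
\begin{align*}
\Lef^{G'}(g,F)&=\tr\bigl(g\mid[H^*(G',F)]\bigr),\\
\Ell^{G'}(g,F)&=\sum_\gamma[G'_\gamma(\Q):I_\gamma(\Q)]^{-1}\,\chi(I_\gamma)\,\Or_\gamma(g)\,\tr F(\gamma).
\end{align*}
Here $\gamma$ runs over the $\Q$-elliptic semisimple conjugacy classes of $G'(\Q)$, and $I_\gamma$ is the connected centralizer.

\begin{Tq}[Goresky--Kottwitz--MacPherson, Franke]\label{ttf}
The number $\Lef^{G'}(g,F)$ is a finite sum of terms indexed by pairs $(P,\gamma)$. Here $P=MN$ is a standard parabolic subgroup and $\gamma$ is a semisimple class in $M(\Q)$ having a fixed point on $X_M$. The term of $(P,\gamma)$ is a multiple of $\Or^M_\gamma(g_P)$. If $\gamma$ is $\Q$-elliptic in $M$ and no root in $N$ vanishes at $\log_P\gamma$, then it equals the term of $\gamma$ in
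$$\Ell^M\bigl(\tau_P(\log_P)\,\delta_P^{-1/2}g_P,\ F_P\bigr).$$
\end{Tq}

This is the main theorem of \cite{GM} for the weight profile $-\infty$, in the adelic form of \cite[\S\S7.12--7.14]{GKM}; see also \cite[Thm.~21]{Fr}. Our $\gamma$ is the element $e^{-1}$ of \cite{GM}. By the product formula, the condition $\Delta_P^+(e)=\emptyset$ there becomes $\tau_P(\log_P\gamma)=1$ away from the walls. We will not need the values of the remaining terms.

\subsection{Review of compact traces}
Let $G'$ be connected reductive over $\Q_p$. For a Levi subgroup $M$, let $\mathbf 1_c^M$ be the characteristic function of the elements of $M(\Q_p)$ whose Newton point is central in $M$. Write $M_P$ for the standard Levi factor of $P$.

\begin{Tq}[Clozel {\cite[Prop.~1]{Cl89}, \cite[\S2]{Cl90}}]
For an admissible representation $\pi$ of finite length and $g\in C_c^\infty(G'(\Q_p))$,
\begin{align}
\tr\pi(g)&=\sum_R\tr(r_R\pi)\bigl(\mathbf 1_c^{M_R}\,\tau_R(\val_R)\,g_R\bigr),\label{clozel1}\\
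\tr\pi(\mathbf 1_c^{G'}g)&=\sum_P(-1)^{a_P-a_{G'}}\tr(r_P\pi)\bigl(\hat\tau_P(\val_P)\,g_P\bigr).\label{clozel2}
\end{align}
\end{Tq}
The second formula follows from the first by \eqref{langlands}.

\section{Proofs of Lemma A and Lemma B}\label{lemmas}
\subsection{Summing over pure inner forms}
We first record two facts about a real group $I$ having $T_\infty$ as an elliptic maximal torus. For $u\in H^1(\R,I)$, let $I_u$ be the corresponding inner form.
\begin{itemize}
\item[(R1)] The fibre of $H^1(\R,T_\infty)\to H^1(\R,I)$ over $u$ has $\mathsf d(I_u)$ elements. Indeed, the map is surjective \cite[Lemma 10.2]{Ko86}, and one can twist by a cocycle with values in $T_\infty$.
\item[(R2)] $(-1)^{q(I_u)}=e(I_u)\,e(\overline I)$, by the formula for the real sign in \cite{Ko83}.
\end{itemize}

\begin{Le}\label{pure}
For every $g\in C_c^\infty(H(\A_f))$,
$$\ST_e^H(g\,h_\infty)=\frac{\tau(H)}{|H^1(\R,T_\infty)|}\sum_{\theta\in\mathcal P(H)}\Ell^{H_\theta}(g,\xi_\cH).$$
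\end{Le}
\begin{proof}
\textit{Reduction to one stable class.} Since $\cH$ is elliptic, $A_H=A_G$. By Lemma \ref{coeff} and the definition of $\chi(I)$, only $\R$-elliptic and $(G,H)$-regular elements contribute to either side. By (Hyp 1), their centralizers are connected \cite[Lemma 3.2]{Ko86}. Maximal tori of $H_\theta$ transfer to the quasi-split group $H$. So each such element of $H_\theta(\Q)$ is geometrically conjugate to an element $\gamma\in H(\Q)$ of the same kind, unique up to stable conjugacy.

Fix $\gamma$ and put $I=H_\gamma$. We must show that its total contribution $\mathcal C_\gamma$ to $\sum_\theta\Ell^{H_\theta}(g,\xi_\cH)$ equals $|H^1(\R,T_\infty)|\SO_\gamma(gh_\infty)$.

\textit{Parametrizing the terms.} Consider pairs consisting of $\theta\in H^1(\Q,H)$ and a conjugacy class in $H_\theta(\Q)$ geometrically conjugate to $\gamma$. They correspond bijectively to classes $u\in H^1(\Q,I)$ \cite[I.5.4--5.5]{Se}. The centralizer attached to $u$ is $I_u$, and the bijection commutes with localization. The condition $\theta\in\mathcal P(H)$ says that the finite part $u_f$ of $u$ lies in
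$$\mathcal D=\bigoplus_{v<\infty}\ker[H^1(\Q_v,I)\to H^1(\Q_v,H)].$$
This set indexes the $H(\A_f)$-classes $\gamma_{u_f}$ in the stable class of $\gamma$, and
$$\SO_\gamma(g)=\sum_{u_f\in\mathcal D}e(I_{u_f})\Or_{\gamma_{u_f}}(g).$$
By \eqref{euler}, (R2) and the product formula $e(I_{u_\infty})=e(I_{u_f})$, we obtain
$$\mathcal C_\gamma=\SO_\gamma(h_\infty)\sum_{u\,:\,u_f\in\mathcal D}\tau(I)\,\mathsf d(I_{u_\infty})\,e(I_{u_f})\Or_{\gamma_{u_f}}(g).$$
It remains to prove that, for each $u_f\in\mathcal D$,
\begin{equation}\label{count}
\sum_{u\mapsto u_f}\tau(I)\,\mathsf d(I_{u_\infty})=|H^1(\R,T_\infty)|.
\end{equation}

\textit{Counting.} Let $A(I)$ be the torsion subgroup of $\pi_1(I)_{\Gamma_\Q}$. A pair $(u_f,u_\infty)$ is the localization of a global class if and only if the sum of its local invariants in $A(I)$ is zero \cite[Prop.~2.6]{Ko86}. In that case it has $|\ker^1(\Q,I)|$ preimages, since this number is invariant under inner twisting. Moreover $\tau(I)\,|\ker^1(\Q,I)|=|A(I)|$; see \cite[\S\S4--5]{Ko84b} and \cite{Ko88}. By (R1), the left side of \eqref{count} is therefore $|A(I)|$ times the size of a fibre of the homomorphism
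$$H^1(\R,T_\infty)=\bigl(X_*(T_\infty)_{\Gamma_\R}\bigr)_{\mathrm{tors}}\longrightarrow A(I).$$
The map $X_*(T_\infty)_{\Gamma_\R}\to\pi_1(I)_{\Gamma_\Q}$ is surjective, and by (Hyp 2) both groups have rank $\dim A_G$. So its kernel is finite, and it is surjective on torsion subgroups. Every fibre thus has $|H^1(\R,T_\infty)|/|A(I)|$ elements. This proves \eqref{count}.
\end{proof}

\subsection{Inverting the topological trace formula}
\begin{Le}\label{invert}
Let $G'$ be connected reductive over $\Q$, and let $g\in C_c^\infty(G'(\A_f))$ be regular. Then
$$\Ell^{G'}(g,F)=\sum_{Q=LU}(-1)^{a_Q-a_{G'}}\Lef^L\bigl(\hat\tau_Q(\log_Q)\,\delta_Q^{-1/2}g_Q,\ F_Q\bigr).$$
\end{Le}
\begin{proof}
\textit{The unspecified terms of Theorem \ref{ttf} vanish.} Let $(P,\gamma)$ index a term. If a root in $N$ vanishes at $\log_P\gamma$, then $g_P$ vanishes on the adelic class of $\gamma$, by regularity.

Suppose instead that $\gamma$ is not $\Q$-elliptic in $M$. After conjugating, we may assume that the centralizer in $M$ of the split centre of $M^0_\gamma$ is the Levi factor $M'$ of a standard $P'\subsetneq P$. It contains $M^0_\gamma$, and hence $\gamma$. By parabolic descent, $\Or^M_\gamma(g_P)$ is a multiple of $\Or^{M'}_\gamma(g_{P'})$.

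Let $\alpha$ be a positive root of $A_{M'}$ in $M$. The determinant on its root space is a rational character of $M'$ that restricts to a positive multiple of $\alpha$. Since $\gamma$ fixes a point of $X_M$, its eigenvalues on $\Lie M$ have complex absolute value $1$. So this character takes the value $\pm1$ at $\gamma$, and $\alpha(\log_{P'}\gamma)=0$. By regularity, $\Or^{M'}_\gamma(g_{P'})=0$. We conclude that
\begin{equation}\label{ttfreg}
\Lef^{G'}(g,F)=\sum_{P=MN}\Ell^M\bigl(\tau_P(\log_P)\,\delta_P^{-1/2}g_P,\ F_P\bigr).
\end{equation}

\textit{Inversion.} Constant terms and the operation $F\mapsto F_P$ are transitive. In particular $\hat\tau_Q(\log_Q)\delta_Q^{-1/2}g_Q$ is regular on $L$. Applying \eqref{ttfreg} to each $L$, the right side of the lemma becomes
$$\sum_{P=MN}\Ell^M\Bigl(\sum_{Q\supset P}(-1)^{a_Q-a_{G'}}\tau_P^Q(\log_P)\,\hat\tau_Q(\log_Q)\,\delta_P^{-1/2}g_P,\ F_P\Bigr).$$
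By \eqref{langlands}, only $P=G'$ survives.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Lemma A]
A regular function on $H(\A_f)$ is regular for each $H_\theta$. Apply Lemma \ref{invert} to each term of Lemma \ref{pure}, move the factor $\delta_Q^{-1/2}$ from the function to the representation, and decompose into irreducible constituents.
\end{proof}

We will use the following property of the Satake transform twice. Let $\phi$ be a spherical function on an unramified group $M(\Q_v)$. Twisting an unramified representation by the character $m\mapsto\langle\val_M(m),a\rangle$, with $a\in A_{\hat M}$, multiplies its Satake parameter by $a$. Hence:
\begin{itemize}
\item[(S)] Restricting $\phi$ to the set $\val_M=\lambda$ amounts to taking the part of its Satake transform that transforms by $\lambda$ under translation by $A_{\hat M}$.
\end{itemize}

\begin{proof}[Proof of Lemma B]
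\textit{Passing to Jacquet modules.} For $m\in L(\Q_p)$ and $u\in U(\Q_p)$, the elements $m$ and $mu$ have conjugate semisimple parts. So multiplication by $\chi^\cH_{b,n}$ commutes with taking constant terms. The same holds for $\psi_p$. Put
$$\pi'=\pi_p\otimes\psi_p,\qquad\phi=\omega(j^{-1}\val_{Q,p})\,(h_p^{\mathrm{ur}})_Q.$$
We must compute $\tr\pi'(\chi^\cH_{b,n}\phi)$ on $L(\Q_p)$.

On the support of $\mathbf 1_c^{M_R}$, the Newton point of $m$ is $\val_R(m)$. So \eqref{clozel1} gives
$$\tr\pi'(\chi^\cH_{b,n}\phi)=\sum_R\tr(r_R\pi')\bigl(\mathbf 1_c^{M_R}\,\tau_R(\val_R)\,\varphi_b(j^{-1}\val_R)\,\phi_R\bigr).$$
Apply \eqref{clozel2} to each $M_R$ and interchange the sums. Since the cones are invariant under positive scaling, the result is
$$\sum_P\tr(r_P\pi')\bigl(\epsilon_b(P,j^{-1}\val_P)\,\phi_P\bigr).$$

\textit{Evaluating the Satake transform.} Each function in the last sum is spherical on $M_P(\Q_p)$. Its trace on $r_P\pi'$ is therefore the sum of the values of its Satake transform on $\Sat_P(\Pi)$. The constant term of $h_p^{\mathrm{ur}}$ on $M_P$ has as Satake transform the restriction of \eqref{satake}, which is
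$$t\longmapsto q^{nd/2}\sum_{\lambda\in\fa_P}\tr\bigl(s\,\eta_p(t)^j\mid V_\lambda\bigr).$$
For $a\in A_{\hat M_P}$ we have $(at)^j=a^jt^j$. By (S), the summand indexed by $\lambda$ is the part supported on $\val_P=j\lambda$. This gives \eqref{local}.
\end{proof}

The last step also shows that, on the support of $(h_p\chi^\cH_{b,n})_Q$, the function $j^{-1}\val_{Q,p}$ takes values in the set $\Omega_Q\subset\fa_Q$ of weights of $A_{\hat L}$ on $V$. This finite set does not depend on $n$.

\section{Proof of Main Theorem}\label{mainproof}
\subsection{The auxiliary prime}\label{aux}
An \emph{exponential sum} on an abelian group $A$ is a finite linear combination of homomorphisms $A\to\CC^\times$.

\begin{Le}\label{exp}
Let $A^+$ be a non-empty subsemigroup of $A$ that generates $A$ as a group. An exponential sum that vanishes on a translate of $A^+$ vanishes identically.
\end{Le}
\begin{proof}
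Distinct characters of $A$ have distinct restrictions to $A^+$. These restrictions are linearly independent by Dedekind's lemma. Translation only multiplies each coefficient by a non-zero scalar.
\end{proof}

Fix $f^p$, and consider the finitely many triples that are unramified outside $\Sigma$, with their chosen transfers $h^p$. By the Chebotarev density theorem there is a prime $v\notin\Sigma\cup\{p,\ell\}$ such that, for all these triples:
\begin{itemize}
\item $G$ and $H$ are split over $\Q_v$;
\item $\eta$ is unramified at $v$, and the transfer factor at $v$ has the unramified normalization;
\item $h^p=h^{p,v}\otimes\mathbf 1_{H(\Z_v)}$.
\end{itemize}
Then $\eta(\sigma_v)=z_v\sigma_v$, where $z_v$ centralizes $\hat H$ and so lies in $Z(\hat H)\subset\hat T$.

For $x\in\X$, let $f_v^x$ and $h_v^x$ be the spherical functions on $G(\Q_v)$ and $H(\Q_v)$ with Satake transforms
$$t\longmapsto\frac1{|W|}\sum_{w\in W}(wx)(t)\qquad\text{and}\qquad t\longmapsto\frac1{|W|}\sum_{w\in W}(wx)(z_vt).$$
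By the fundamental lemma for the spherical Hecke algebra \cite{Ng,Ha}, $h^{p,v}h_v^x$ is a transfer of $f^{p,v}f_v^x$. For $x=0$ these functions are $h^p$ and $f^p$. Since $f_v^x$ is spherical, no further triple enters Theorem \ref{stf} when $f^p$ is replaced by $f^{p,v}f_v^x$.

For each standard parabolic subgroup $Q=LU$ of each $H$, let $\mathcal R_Q\subset\fa_Q^*$ consist of the roots of $A_L$ in $U$ and of the fundamental weights that define $\hat\tau_Q$. Consider the linear forms
\begin{equation}\label{forms}
x\longmapsto\beta\bigl((wx)_Q\bigr),\qquad\beta\in\mathcal R_Q,\ w\in W.
\end{equation}
They are finite in number, rational and non-zero, so none of them vanishes at $y$. Let $\X^+$ be the set of $x\in\X$ at which each of them has the same sign as at $y$. It is the set of lattice points in a non-empty open convex cone. Hence it is a semigroup that generates $\X$.

\begin{Le}\label{cutoff}
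There is $x_0\in\X$ with the following property. Let $x\in x_0+\X^+$, and let $n$ be sufficiently large in terms of $x$. Then $g=h^{p,v}\cdot h_v^x\cdot h_p\chi^\cH_{b,n}$ is regular. For every $\Pi=(\cH,\theta,Q,\pi)$,
$$\tr\pi\bigl(\hat\tau_Q(\log_Q)\,g_Q\bigr)=\frac{\Theta_\Pi(f^p)}{|W|}\sum_{w\in W}(wx)(z_vt_{\pi,v})\,\Lambda_b(\Pi,n;\omega^w_Q).$$
Here $t_{\pi,v}\in\hat T$ is the Satake parameter of $\pi_v$, and both sides are zero if $\pi_v$ is ramified.
\end{Le}
\begin{proof}
\textit{The support of the constant term.} By (S), the function $\val_{Q,v}$ takes only the values $(wx)_Q$ on the support of $(h_v^x)_Q$. So every $m$ in the support of $g_Q$ satisfies
$$\log_Q(m)=-(j\log p)\,\lambda-(\log v)\,(wx)_Q+\lambda',$$
where $\lambda\in\Omega_Q$, $w\in W$, and $\lambda'$ lies in the finite set $\log_Q(\operatorname{supp}h^{p,v}_Q)$. This last set depends on neither $x$ nor $n$.

Take for $x_0$ a large multiple of an element of $\X^+$. Then, for $x\in x_0+\X^+$, each form \eqref{forms} has the same sign at $x$ as at $y$, and $(\log v)|\beta((wx)_Q)|>|\beta(\lambda')|$. Given $x$, take $n$ so large that $(j\log p)|\beta(\lambda)|$ exceeds the sum of these two quantities whenever $\beta(\lambda)\neq0$.

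For $\beta\in\mathcal R_Q$, the number $\beta(\log_Qm)$ is now non-zero. Its sign is that of $-\beta(\lambda)$ if $\beta(\lambda)\neq0$, and that of $-\beta((wy)_Q)$ otherwise. Hence $g$ is regular, and
$$\hat\tau_Q(\log_Qm)=\omega^w_Q(\lambda).$$

\textit{Factoring the trace.} Decompose $g_Q$ according to the values $\val_{Q,p}=j\lambda$ and $\val_{Q,v}=\kappa$. On each piece the cut-off is constant, equal to $\omega^w_Q(\lambda)$ for any $w$ with $(wx)_Q=\kappa$. The trace of a piece is a product of three factors.

At $v$, the factor is zero if $\pi_v$ is ramified. Otherwise, by (S), it is
$$\frac1{|W|}\sum_{w\,:\,(wx)_Q=\kappa}(wx)(z_vt_{\pi,v}).$$
Away from $p$ and $v$, the factor is $\tr\pi^{p,v}(h_Q^{p,v})$, which equals $\Theta_\Pi(f^p)$ when $\pi_v$ is unramified. At $p$, it is $\Lambda_b(\Pi,n;\mathbf 1_{\{\lambda\}})$, by Lemma B. Summing over $\lambda$ and $\kappa$ gives the formula.
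\end{proof}

\subsection{Completion of the proof}\label{completion}
For $(n,x)\in\Z\times\X$, define
\begin{align*}
\Phi(n,x)&=c_b(n,f^{p,v}f_v^x,\xi),\\
\Psi(n,x)&=\sum_\Pi m(\Pi)\,\frac{\Theta_\Pi(f^p)}{|W|}\sum_{w\in W}(wx)(z_vt_{\pi,v})\,\Lambda_b(\Pi,n;\omega^w_Q),
\end{align*}
where $\Pi$ runs over the same data as in the Theorem.

\textit{The function $\Psi$ is an exponential sum.} There are finitely many choices of $(\cH,\theta,Q)$. If $\Theta_\Pi(f^p)\neq0$, then $\pi^p$ has a fixed vector under an open compact subgroup that depends only on $h^p$. If some $\Sat_P(\Pi)$ is non-empty, then $\pi_p\otimes\psi_p$ has an Iwahori-fixed vector. By admissibility of the cohomology, the contributing $\Pi$ lie in a finite set independent of $n$ and $x$. By \eqref{local}, each term is an exponential sum on $\Z\times\X$.

\textit{The function $\Phi$ is an exponential sum.} Choose a small $K^{p,v}$ under which $f^{p,v}$ is bi-invariant. At level $K^{p,v}G(\Z_v)$, each cohomology group is finite dimensional. It carries commuting actions of $\Frob_q$, of $f^{p,v}$ and of the commutative spherical algebra at $v$. On a joint generalized eigenspace with Frobenius eigenvalue $\alpha$ and Satake parameter $t$, the trace of $\Frob_q^n\times f^{p,v}f_v^x$ is a constant times $\alpha^n\sum_w(wx)(t)$.

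\textit{Interpolation.} Let $x\in x_0+\X^+$. For all sufficiently large $n$, Theorem \ref{stf}, Lemma A and Lemma \ref{cutoff} give
$$\Phi(n,x)=\Psi(n,x).$$
By Lemma \ref{exp} for the group $\Z$, this holds for all $n\in\Z$. Now fix $n$. By Lemma \ref{exp} for the group $\X$, it holds for all $x\in\X$. At $x=0$ we have $\Phi(n,0)=c_b(n,f^p,\xi)$. Since $\Lambda_b$ is linear in $\omega$, the value $\Psi(n,0)$ is the right side of \eqref{main}. This proves the Theorem.\qed

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor1}]
\textit{Isolating an eigensystem.} At a fixed level, only finitely many eigensystems occur on the two sides of \eqref{main}. The eigensystem of $\Pi$ is $(\eta(t_{\pi,v}))_v$. Choose a spherical Hecke operator, away from a large finite set of primes, that acts as the projector onto the generalized $\fc$-eigenspace in all the spaces concerned. Multiplying $f^p$ by it and using the fundamental lemma, we see that \eqref{main} holds for the $\fc$-parts.

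Let $\mathcal S_\fc$ be the set of data $\Pi$ with eigensystem $\fc$ and $m(\Pi)\neq0$. Since $\fc$ is primitive, each of them has the trivial triple, with group $G^*$, and has $Q=G^*_\theta$. By Lemma B, for $n\geq1$ the $\fc$-part of $c_b(n,f^p,\xi)$ is
\begin{equation}\label{cpart}
\sum_{\Pi\in\mathcal S_\fc}m(\Pi)\,\tr\pi\bigl(h^p\cdot h_p\chi_{b,n}\bigr).
\end{equation}

\textit{Comparison with $G$.} Let $f_\infty$ be the Euler--Poincar\'e function of $\xi$ on $G(\R)$. Its orbital integral at an $\R$-elliptic $\gamma$ with centralizer $I$ is $(-1)^{q(I)}\mathsf d(I)\overline v(I)^{-1}\tr\xi(\gamma)$, and its other semisimple orbital integrals vanish \cite[Thm.~5.1]{Ar89}. So, for $f\in C_c^\infty(G(\A_f))$, the number $\Ell^G(f,\xi)$ is the elliptic part of the trace formula for $ff_\infty$.

By (R1) and (R2), the $s$-weighted sum of the orbital integrals of $f_\infty$ over the stable class of a $(G,H)$-regular $\gamma\in T_\infty(\R)$ is
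$$e(\overline I)\,\overline v(I)^{-1}\tr\xi(\gamma)\sum_u\langle u,s\rangle,$$
where $u$ runs over $\ker[H^1(\R,T_\infty)\to H^1(\R,G)]$. Thus a transfer of $f_\infty$ is $k_\cH h_\infty$ for a constant $k_\cH$, and $k_\cH=\mathsf d(G)$ for the trivial triple. The stabilization of the elliptic terms (\cite[Thm.~9.6]{Ko86} and \cite{Ko88}) gives
$$\Ell^G(f,\xi)=\sum_\cH k_\cH\,\iota(G,H)\ST_e^H(f^Hh_\infty).$$

Repeat Sections \ref{aux} and \ref{completion} without the variable $n$, including the parabolic subgroups of $G$ in \eqref{forms}. Expand the left side by Lemma \ref{invert} and the right side by Lemma A. In the proof of Lemma \ref{cutoff} we now have $\lambda=0$, and both sides are exponential sums on $x_0+\X^+$. Evaluating these sums at $x=0$ gives an identity of induced characters, in which each cut-off is replaced by the constant $\omega_Q(0)$. Its $\fc$-part is
$$\sum_{\pi\in\fc}m_G(\pi)\tr\pi(f)=\mathsf d(G)\sum_{\Pi\in\mathcal S_\fc}m(\Pi)\tr\pi(f^{G^*}).$$
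Since $G^*_{\Q_p}=G_{\Q_p}$, we may take $f=f^p\cdot h_p\chi_{b,n}$. Comparing with \eqref{cpart} and using Lemma B proves the corollary for $n\geq1$. Lemma \ref{exp} extends it to all $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
\textit{The representations of the $L$-groups.} We claim that the action of $s$ on $V$ commutes with that of $\eta(\hat H\rtimes W_E)$. For $w\in\Gamma_\Q$ we have $w(s)=a_ws$, where $a$ is a locally trivial cocycle with values in $Z(\hat G)$. The central character of $V$ is $\Gamma_E$-invariant. So it sends $a$ to a character of $\Gamma_E$ that is trivial on all decomposition groups, and hence trivial. This proves the claim.

For $\lambda\in\fa_Q$ and $\alpha\in\CC^\times$, let $V_{\lambda,\alpha}\subset V$ be the subspace on which $A_{\hat L}$ acts by $\lambda$ and $s$ acts by $\alpha$. By the claim, it is a representation of $\hat L\rtimes W_E$ through $\eta$. It does not depend on $p$.

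\textit{An identity at almost all primes.} Let $f=\vol(K)^{-1}\mathbf 1_K$, and fix local transfer factors and transfers $f^H$. Choose $\Sigma\ni\ell$ so that, outside $\Sigma$, all data are unramified and $f$ and the non-zero $f^H$ are units. For $\mathfrak p\nmid\Sigma$, apply the Theorem with $b=*$. Only $P=L_{\Q_p}$ contributes to \eqref{local}, so for all $n$,
$$\sum_i(-1)^i\tr(\Frob_{\mathfrak p}^n\mid H^i_c)=\sum_{\Pi,\lambda,\alpha}C(\Pi,\lambda,\alpha)\;q^{nd/2}\tr\bigl(\eta(t_{\pi,p})^j\mid V_{\lambda,\alpha}\bigr).$$
Here $C(\Pi,\lambda,\alpha)=m(\Pi)\tr(\Ind_Q\pi)(f^H)\,\omega_Q(\lambda)\,\alpha$. These coefficients are independent of $\mathfrak p$, and only finitely many terms are non-zero.

\textit{Rational exponents.} By independence of characters, the last formula is an identity in the group algebra $\CC[\CC^\times]$. It writes the virtual multiset of Frobenius eigenvalues as a combination, with coefficients $C(\Pi,\lambda,\alpha)$, of elements of $\Z[\CC^\times]$. Apply a $\Q$-linear projection $\CC\to\Q$ fixing $1$ to the coefficients. The identity remains true for all $\mathfrak p\nmid\Sigma$ at once, now with rational coefficients. Let $N$ be a common denominator.

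Taking Euler products writes $\zeta^\Sigma(S_K,\xi,z)^N$ as a product of integral powers of the functions
$$L^\Sigma\bigl(z-d/2,\ \pi,\ \Ind_{\hat L\rtimes W_E}^{{}^LL}V_{\lambda,\alpha}\bigr).$$
Finally, each $\pi$ is the finite part of an automorphic representation, by Franke's theorem. By \cite{La79}, its Satake parameters at almost all primes come from a cuspidal representation of a Levi subgroup of $L$. Restricting to the $L$-group of that Levi subgroup and enlarging $\Sigma$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar89} J.~Arthur, \emph{The $L^2$-Lefschetz numbers of Hecke operators}, Invent. Math. 97 (1989).
\bibitem{Ar02} J.~Arthur, \emph{A stable trace formula. I. General expansions}, J. Inst. Math. Jussieu 1 (2002).
\bibitem{Ar05} J.~Arthur, \emph{An introduction to the trace formula}, Clay Math. Proc. 4 (2005).
\bibitem{BMS} A.~Bertoloni Meli and S.~W.~Shin, \emph{The stable trace formula for Igusa varieties, II}, arXiv:2205.05462.
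\bibitem{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).
\bibitem{Cl89} L.~Clozel, \emph{Orbital integrals on $p$-adic groups: a proof of the Howe conjecture}, Ann. of Math. 129 (1989).
\bibitem{Cl90} L.~Clozel, \emph{The fundamental lemma for stable base change}, Duke Math. J. 61 (1990).
\bibitem{Fr} J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup. 31 (1998).
\bibitem{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson, \emph{Discrete series characters and the Lefschetz formula for Hecke operators}, Duke Math. J. 89 (1997).
\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{The topological trace formula}, J. Reine Angew. Math. 560 (2003).
\bibitem{Ha} T.~Hales, \emph{On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. 47 (1995).
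\bibitem{Ke} D.~Kelkar, \emph{Stable trace formula for Newton strata of Shimura varieties}, arXiv:2609.18665.
\bibitem{KSZ} M.~Kisin, S.~W.~Shin and Y.~Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381, version of November 2026.
\bibitem{Ko83} R.~Kottwitz, \emph{Sign changes in harmonic analysis on reductive groups}, Trans. Amer. Math. Soc. 278 (1983).
\bibitem{Ko84a} R.~Kottwitz, \emph{Shimura varieties and twisted orbital integrals}, Math. Ann. 269 (1984).
\bibitem{Ko84b} R.~Kottwitz, \emph{Stable trace formula: cuspidal tempered terms}, Duke Math. J. 51 (1984).
\bibitem{Ko86} R.~Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem{Ko88} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem{Ko90} R.~Kottwitz, \emph{Shimura varieties and $\lambda$-adic representations}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
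\bibitem{Kr1} A.~Kret, \emph{The basic stratum of some simple Shimura varieties}, Math. Ann. 356 (2013).
\bibitem{Kr2} A.~Kret, \emph{Combinatorics of the basic stratum}, arXiv:1211.3323.
\bibitem{Kr3} A.~Kret, \emph{The trace formula and the existence of PEL type abelian varieties modulo $p$}, arXiv:1209.0264.
\bibitem{KS} A.~Kret and S.~W.~Shin, \emph{$H^0$ of Igusa varieties via automorphic forms}, arXiv:2102.10690.
\bibitem{La77} R.~Langlands, \emph{Shimura varieties and the Selberg trace formula}, Canad. J. Math. 29 (1977).
\bibitem{La79} R.~Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1 (1979).
\bibitem{Lau} G.~Laumon, \emph{Sur la cohomologie \`a supports compacts des vari\'et\'es de Shimura pour $\mathrm{GSp}(4)_\Q$}, Compositio Math. 105 (1997).
\bibitem{Li} Y.~Liu, \emph{The cohomology of certain intermediate strata of Kottwitz varieties}, arXiv:2507.04122.
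\bibitem{Mo10} S.~Morel, \emph{On the cohomology of certain noncompact Shimura varieties}, Ann. of Math. Stud. 173, 2010.
\bibitem{Mo11} S.~Morel, \emph{Cohomologie d'intersection des vari\'et\'es modulaires de Siegel, suite}, Compos. Math. 147 (2011).
\bibitem{Ng} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Se} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.
\bibitem{Sh} S.~W.~Shin, \emph{Galois representations arising from some compact Shimura varieties}, Ann. of Math. 173 (2011).
\bibitem{We} R.~Weissauer, \emph{Endoscopy for $\mathrm{GSp}(4)$ and the cohomology of Siegel modular threefolds}, Lecture Notes in Math. 1968, Springer, 2009.
\bibitem{Zh} Y.~Zhu, \emph{The stabilization of the Frobenius--Hecke traces on the intersection cohomology of orthogonal Shimura varieties}, arXiv:1801.09404.
\end{thebibliography}
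\end{document}
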